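# Discrete curvature and the Liouville field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We glue equilateral triangles according to a mated-CRT map with Poisson vertices and uniformise the resulting surface. We show that, for every $\gamma\in(0,2)$, the recentred logarithm of the conformal factor converges to $\Phi/Q$, where $\Phi$ is the field of $\gamma$-Liouville quantum gravity and $Q=2/\gamma+\gamma/2$. Consequently the discrete curvature converges, without any rescaling, to $-\Delta\Phi/Q$. This proves, for these maps in their conformal embedding, the scaling limit conjectured by Contreras Hip and Gwynne. The proof adapts the method of Berestycki, Laslier and Ray for the winding of spanning trees, with $\log|g'|$ in the role of $\arg g'$.

## 1. Introduction

### 1.1 Main results

Consider a triangulation of the plane and make every face a Euclidean equilateral triangle of side one. The resulting surface is flat except at the vertices, and a vertex $v$ carries curvature $\frac\pi3(6-\deg v)$. Random surfaces of this kind are the discrete models of Liouville quantum gravity (LQG). In the continuum theory the metric is written in conformal coordinates, and the logarithm of its density is a variant of the Gaussian free field (GFF). It is natural to ask whether the logarithm of the discrete density converges to that field. Since its Laplacian is minus the curvature, this is also a question about the scaling limit of curvature.

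We answer it for **mated-CRT maps**. Fix $\gamma\in(0,2)$ and let $(L,R)$ be a two-sided Brownian motion with correlation $-\cos(\pi\gamma^2/4)$. An independent unit-rate Poisson process cuts $\mathbb R$ into closed intervals $(I_j)_{j\in\mathbb Z}$, with $0\in I_0$. The vertex set is $\mathbb Z$, drawn on a line, and consecutive integers are joined. Nonconsecutive $j<k$ are joined by an arc above the line if
$$L_s=L_t=\inf_{[s,t]}L\quad\text{for some } s\in I_j,\ t\in I_k,$$
and by an arc below it if the same holds for $R$. This gives a triangulation of the plane, possibly with double edges. Let $M$ be the corresponding equilateral surface.

Let $\Phi^*$ be a $\gamma$-quantum cone, decorated by an independent space-filling SLE $\eta$ parametrised by quantum area, and embedded so that $\eta(0)=0$ and $\eta(1)=1$. Write $\mu_{\Phi^*}$ for its area measure and set $Q=2/\gamma+\gamma/2$.

**Theorem 1.1.** *Almost surely $M$ is conformally equivalent to $\mathbb C$. Let $U_n:M\to\mathbb C$ be the conformal map sending the vertices $0$ and $n$ to the points $0$ and $1$. As $n\to\infty$, jointly in law,*
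$$\frac1n\sum_v\delta_{U_n(v)}\longrightarrow\mu_{\Phi^*},\qquad \frac\pi3\sum_v(6-\deg v)\,\delta_{U_n(v)}\longrightarrow-\frac1Q\,\Delta\Phi^* .$$

Convergence means joint convergence of the integrals against any finite family of functions in $C_c^\infty(\mathbb C)$. The second sum is not normalised, although a bounded region contains order $n$ of its terms.

The curvature limit follows from a stronger statement. Write the metric of $M$ in the coordinate $U_n$ as $e^{2\sigma_n(z)}|dz|^2$.

**Theorem 1.2.** *There is a deterministic function $m$, with $m(x+a)-m(x)\to a/(\gamma Q)$ locally uniformly in $a$ as $x\to\infty$, such that*
$$\sigma_n-m(\log n)\longrightarrow \frac1Q\,\Phi^*$$
*in law, jointly with the limits in Theorem 1.1.*

### 1.2 Discussion of the results

**The constant.** Applying the smooth formula to the metric $e^{\gamma\Phi}|dz|^2$ would give the curvature measure $-\frac\gamma2\Delta\Phi$. The true coefficient $1/Q$ is smaller. It is the one compatible with Gauss–Bonnet: an LQG sphere has $\Phi\approx-2Q\log|z|$ at an unmarked point at infinity, so $-\Delta\Phi/Q$ has total mass $4\pi$.

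**Relation to earlier results on curvature.** Contreras Hip and Gwynne [CG] defined a Gaussian curvature for LQG, for which the curvature measure is a multiple of $\Delta\Phi$. They conjectured that it is the scaling limit of the discrete curvature of random planar maps. For mated-CRT maps drawn in the plane using SLE, they proved that the curvature summed against a $C_c^2$ function has size $n^{o(1)}$. They also showed that the total curvature of an SLE segment has order $n^{1/4}$, so the regularity of the test function matters. To our knowledge the conjectured convergence had not been proved for any model or embedding.

**Relation to earlier results on embeddings.** Convergence of the counting measure is known for the Tutte embedding of mated-CRT maps [GMS1] and for the Cardy embedding of uniform triangulations [HS]. Holden and Yu treat uniformisation and circle packing, in ergodic scale-free environments [HY1] and for tree-weighted maps [HY2]. The first limit in Theorem 1.1 is a result of that type, and we include a proof only to be self-contained. Such results locate vertices up to $o(1)$, whereas $\sigma_n$ depends on the derivative of the embedding inside single triangles.

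Our quasiconformal argument is in the spirit of [IM], and the cell statistic of Section 3 comes from [GMS1, GMS2].

### 1.3 A conjecture

We expect Theorem 1.2 to hold for uniform triangulations, with $1/Q=\sqrt6/5$. We do not prove this. Nor do we treat other embeddings of mated-CRT maps, such as the SLE embedding used for the estimates of [CG]. Closeness of two embeddings does not by itself give closeness of their curvature sums.

### 1.4 Overview of the proof

Berestycki, Laslier and Ray [BLR] show that the winding of a uniform spanning tree converges to a GFF. Winding changes by $\arg g'$ under a conformal map $g$. They split it into a macroscopic part, identified through this rule, and a divergent microscopic part. The microscopic part is never computed. It is local and has a deterministic mean, so its fluctuations vanish against test functions. We apply this idea to $\sigma$, which changes by $-\log|g'|$.

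**Step 1.** We attach to each Euclidean disc a conformal chart of $M$ that depends only on the randomness inside that disc. These charts converge to the identity.

**Step 2.** The change of coordinates rule expresses $\sigma$ through the conformal factors of many small charts, whose fluctuations average out.

**Step 3.** What remains is the unknown mean $m$, evaluated at the local density of vertices. Consistency between scales forces $m$ to have slope $1/(\gamma Q)$, and this produces $\Phi/Q$.

**Step 4.** We have no rate of convergence in Step 1, so errors cannot be summed over scales. Instead we show that unbounded fluctuations would have to grow faster than any power of $\log n$. A deterministic bound rules this out.

### 1.5 Organisation of the paper

Section 2 collects background and Section 3 proves estimates on cells. Step 1 is in Section 4 and Steps 2–4 are in Section 5. Section 6 deduces the theorems.

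Positive constants $c,C$ depend only on $\gamma$ and may vary; $C_r$ may also depend on $r$. We write $B(z,r)$ for a Euclidean disc, $B_s=B(0,s)$ and $\mathbb D=B_1$.

## 2. Background

### 2.1 Conformal factors

From now on a conformal map may reverse orientation. Let $u$ be an injective conformal map from an open subset of $M$ into $\mathbb C$. Measuring $|u'|$ in the flat metric, whose area element is $dA$, put
$$\sigma_u=-\log|u'|,\qquad d\nu_u=|u'|^2\,dA .$$
Thus $\nu_u$ is the pullback of Lebesgue measure. For conformal $g$,
$$\sigma_{g\circ u}=\sigma_u-\log|g'(u)|,\qquad d\nu_{g\circ u}=|g'(u)|^2\,d\nu_u. \tag{2.1}$$
The function $\sigma_u\circ u^{-1}$ is harmonic away from the images of vertices. Near $u(v)$ it equals $(\frac{\deg v}6-1)\log|z-u(v)|+O(1)$. Hence
$$-\Delta(\sigma_u\circ u^{-1})=\frac\pi3\sum_v(6-\deg v)\,\delta_{u(v)}. \tag{2.2}$$

**Lemma 2.1.** *Let $x\ge1$, let $T$ be a union of at most $e^{3x}$ triangles, and let $T^+$ be its neighbourhood of radius $2$ in $M$. Suppose that $u$ is defined on $T^+$, that $|u|\le1$, and that all degrees in $T^+$ are at most $d$. Then*
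$$\int_T|\sigma_u|\,d\nu_u\le C(x+d)\,\nu_u(T^+)+e^{-x}.$$

*Proof.* The set $\{0\le\sigma_u\le4x\}$ contributes at most $4x\,\nu_u(T)$. On $\{\sigma_u>4x\}$ we have $\sigma_ue^{-2\sigma_u}\le e^{-4x}$, so this set contributes at most $e^{-x}$.

Let $\delta$ be the distance to the nearest vertex. Cauchy's estimate gives $-\sigma_u\le\log(1/\delta)$. The balls of radius $1/2$ about the vertices are disjoint, and the ball about $v$ has a conformal coordinate $\zeta\in\mathbb D$ with $|\zeta|=(2\delta)^{6/\deg v}$. The circle means of $|du/d\zeta|^2$ increase with the radius. So on this ball $\int\log(1/|\zeta|)\,d\nu_u\le\frac12\int d\nu_u$. Summing over the balls bounds the negative part by $Cd\,\nu_u(T^+)$. ∎

### 2.2 Liouville quantum gravity and mating of trees

Let $\Phi$ be a whole-plane GFF with circle averages $\Phi_r(z)$, normalised by $\Phi_1(0)=0$. Its covariance in $\mathbb D$ is $-\log|z-w|$. The LQG measure $\mu_\Phi$ has Lebesgue measure as its mean in $\mathbb D$, and the mass of a ball has all negative moments. Under $w\mapsto z+rw$ the field transforms to $\Phi(z+r\,\cdot)+Q\log r$ [DS].

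Let $\eta$ be an independent whole-plane space-filling $\mathrm{SLE}_{16/\gamma^2}$. We use the following published facts.

**(F1)** The curve $\eta$ is a function of a whole-plane GFF $\Psi$ taken modulo $2\pi\chi$, where $\chi=2/\gamma-\gamma/2$. Modulo parametrisation, its law is invariant under translations, rotations and dilations. A fixed point is a.s. visited once. The segments of $\eta$ inside a disc are determined by $\Psi$ on any larger disc. See [MS] and [GMS2, Section 2].

**(F2)** Fix $\zeta\in(0,1)$. Outside an event of probability $O(\varepsilon^A)$ for every $A$, the following holds for all $\delta\le\varepsilon$: each segment of $\eta$ in $\mathbb D$ of diameter at least $\delta^{1-\zeta}$ contains a ball of radius $\delta$. See [GHM, Proposition 3.4 and Remark 3.9].

**(F3)** In its circle average embedding, the $\gamma$-quantum cone $\Phi^{\rm c}$ agrees in law on $\mathbb D$ with $\Phi-\gamma\log|\cdot|$. For each $k$ there is $R_k$, determined by the field, such that $\Phi^{\rm c}(R_k\,\cdot)+Q\log R_k-k$ has the law of $\Phi^{\rm c}$. Moreover $R_k\to\infty$ as $k\to\infty$. See [DMS, Section 4].

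**(F4)** If $\eta$ is parametrised by $\mu_{\Phi^{\rm c}}$ with $\eta(0)=0$, its boundary length process is the Brownian motion $(L,R)$. The relation $\eta(s)=\eta(t)$ is the equivalence relation generated by $L_s=L_t=\inf_{[s,t]}L$ and its analogue for $R$. See [DMS, GHMS].

Take the Poisson process of Section 1.1 to have rate $n$. By Brownian scaling this does not change the law of $M$. Its image under $\eta$ is a Poisson process $\Pi$ of intensity $n\mu_{\Phi^{\rm c}}$. The **cell** of a vertex $v$ is $H_v=\eta(I_v)$.

The map can be read from the cells. Edges correspond to shared boundary arcs, and their cyclic order at $v$ is the order of these arcs around $H_v$; see [GMS1]. This description uses only $\eta$ and $\Pi$, so we can use it for other intensities.

The cells are compact and connected. They form a locally finite cover of $\mathbb C$ with overlaps of zero area, and adjacent cells intersect. By (F4), the cells containing a given point span a connected subgraph. The same is therefore true of the cells meeting any connected set.

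For $E\subset\mathbb C$, let $M(E)$ be the union of the open stars of the vertices whose cells meet $E$. It is connected whenever $E$ is. Write $v(z)$ for a vertex whose cell contains $z$. Finally, define $G:M\to\mathbb C$ by sending each vertex to the initial point of its cell and interpolating affinely on triangles. This map need not be injective.

### 2.3 Local environments

Under $\mathbb P_x$ we use the field $\Phi$, and $\Pi$ has intensity $e^x\mu_\Phi$ in $\mathbb D$. The intensity outside $\mathbb D$ plays no role, and we take it to be Lebesgue measure. The **environment** in a set is the restriction of $(\Phi,\Psi,\Pi)$ to that set. The **size** of a disc $B(z,r)\subset\mathbb D$ is
$$x(z,r)=x+\gamma\Phi_r(z)+\gamma Q\log r. \tag{2.3}$$
If $r=e^{-t}$, then $x(z,r)-x$ is Gaussian with mean $-\gamma Qt$ and variance $\gamma^2t$.

Map $B(z,r)$ to $\mathbb D$ and subtract $\Phi_r(z)$ from the field. Given $x(z,r)$, the rescaled environment has law $\mathbb P_{x(z,r)}$. For $z=0$ this remains true at stopping times of the circle average process run inwards. So anything defined from the environment in $\mathbb D$ has a counterpart in each $B(z,r)$.

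**Lemma 2.2.** *Let $B(z,\rho)\subset\mathbb D$ and $r\le\rho/2$. Let $\mathcal F$ be generated by $x(z,r)$ and the environment outside $B(z,\rho)$. If $Z$ is a function of the environment in $B(z,r)$, then*
$$\mathbb E\big[\mathbb E[Z\mid\mathcal F]^4\,\big|\,x(z,r)\big]\le C\,\mathbb E[Z^2\mid x(z,r)]^2. \tag{2.4}$$
*If moreover $\mathbb E[Z\mid x(z,r)]=0$, then*
$$\|\mathbb E[Z\mid\mathcal F]\|_2\le(r/\rho)^c\,\|Z\|_2. \tag{2.5}$$

*Proof.* Expand both fields in Fourier series on the circles $\partial B(z,e^{-t})$. The modes of frequency $k\ge1$ are independent stationary Ornstein–Uhlenbeck processes in $t$, of rate $k$. The zero mode of $\Psi$ is an independent stationary Brownian motion on $\mathbb R/2\pi\chi\mathbb Z$. Together they form a Markov process $\Xi$, independent of the increments of the zero mode of $\Phi$.

The value of $\Xi$ at radius $\rho$ is independent of $x(z,r)$, because the covariance of $\Phi_r(z)$ with $\Phi$ is constant on $\partial B(z,\rho)$. Hence, for fixed $x(z,r)$, conditioning on $\mathcal F$ amounts to conditioning on $\Xi$ at radius $r$ and then applying the semigroup of $\Xi$ for time $\log(\rho/r)\ge\log 2$.

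This semigroup has a spectral gap, which gives (2.5). At times at least $\log2$ it is bounded from $L^2$ to $L^4$, by Nelson's hypercontractivity [N] and the boundedness of the heat kernel on the circle. This gives (2.4). ∎

In particular, suppose that $Z$ and $Z'$ belong to discs of radius $r\le1/20$ centred at $z,z'\in B_{0.8}$, and that $Z$ is centred given its size. Then, with some $c\le1$,
$$|\mathbb E[ZZ']|\le C\min\{1,(r/|z-z'|)^c\}\,\|Z\|_2\|Z'\|_2. \tag{2.6}$$

## 3. Discrete estimates on mated-CRT maps

Let $\mathcal R$ be the event that all cells meeting $B_{0.9}$ have diameter at most $1/100$. By (F1), the environment in $\mathbb D$ determines $\mathcal R$. On $\mathcal R$ it also determines the cells meeting $B_{0.8}$ and their incident triangles.

**Lemma 3.1.** *There is $a>0$ such that the following hold.*

1. *For $x\ge1$, with $\mathbb P_x$-probability at least $1-Ce^{-cx}$, every cell meeting $B_{0.9}$ has diameter at most $e^{-ax}$.*
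2. *For all $x$ and $k$, the probability that $\mathcal R$ holds and some cell meeting $B_{0.8}$ has degree greater than $k$ is at most $Ce^{x-ck}$.*

*Proof.* (1) Put $\delta=e^{-ax}$. By (F2) with $\zeta=1/2$, outside an event of probability $O(\delta)$ any offending cell contains a ball of radius $\delta^2/4$. The interior of a cell contains no point of $\Pi$. So one of $O(\delta^{-4})$ fixed balls of radius $\delta^2/8$ is empty.

By scaling and negative moments, all these balls have mass at least $\delta^C$, outside an event of probability $O(\delta)$. The conditional probability that one of them is empty is then at most $C\delta^{-4}\exp(-e^x\delta^C)$. Take $a$ small.

(2) First consider the cone, with a Poisson process of any rate and a point added at time $0$. Consider the interval $[0,t_1]$ that starts there. Its future $L$-neighbours are the intervals in which the running minimum of $L$ after $t_1$ decreases, up to the one in which this minimum passes below $\inf_{[0,t_1]}L$.

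By the strong Markov property and lack of memory, the successive decreases are independent exponential variables. The depth $L_{t_1}-\inf_{[0,t_1]}L$ is an independent variable with the same law. So the number of these neighbours is geometric with parameter $1/2$. The same applies in the past and to $R$. Thus the degree exceeds $k$ with probability at most $Ce^{-ck}$, whatever the rate.

Under $\mathbb P_x$, count the points $z\in\Pi\cap B_{0.81}$ such that the cell starting at $z$ has degree greater than $k$, and this cell and all cells meeting it lie in $B(z,0.03)$. By the Mecke formula and Girsanov's theorem, the expected count is $e^x$ times the integral over $z$ of the probability of this event, with $z$ added to $\Pi$ and $-\gamma\log|\cdot-z|$ added to $\Phi$.

The event depends only on the environment in $B(z,0.05)$. By (F3), the field there is a rescaled cone plus an independent constant, and the constant only changes the Poisson rate. So the integrand is at most $Ce^{-ck}$. ∎

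The Dirichlet energy of $G$ is controlled by
$$\Lambda(z)=\frac{\deg(v)\operatorname{diam}(H_v)^2}{\operatorname{Leb}(H_v)},\qquad v=v(z).$$

**Lemma 3.2.** *We have $\sup_{x\in\mathbb R}\mathbb E_x[\Lambda(0)^2\mathbf 1_{\mathcal R}]<\infty$.*

*Proof.* Fix $\zeta\in(0,1/2)$ and $k\ge1$, and suppose first that $x\le k$. With probability at least $1-\pi e^{-k}$ there is no point of $\Pi$ in $B_{e^{-k}}$, and then $H_{v(0)}$ has diameter at least $e^{-k}$.

Apply (F2) with $\varepsilon=e^{-\zeta k}$. Outside an event of probability $C_\zeta e^{-k}$, every segment in $\mathbb D$ with diameter $d\in[e^{-k},1]$ contains a ball of radius $de^{-2\zeta k}$. Together with Lemma 3.1(2), this gives
$$\mathbb P_x\big(\mathcal R,\ \Lambda(0)>Cke^{4\zeta k}\big)\le C_\zeta e^{-ck}, \tag{3.1}$$
where $c$ does not depend on $\zeta$.

If $x>k$, decrease $r$ until $x(0,r)=k$ for the first time. The rescaled environment has law $\mathbb P_k$, under which $\mathcal R$ fails with probability at most $Ce^{-ck}$. Since $\Lambda(0)$ is scale invariant, (3.1) holds again. Now take $\zeta<c/10$. ∎

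For $x\ge x_0$, define the **good event** $\mathcal G$ by three conditions.

- The cells meeting $B_{0.9}$ have diameter at most $e^{-ax}$, and there are at most $e^{2x}$ of them.
- The cells meeting $B_{0.8}$ have degree at most $C_1x$.
- Every square $E\subset B_{0.8}$ of the grid $e^{-bx}\mathbb Z^2$ satisfies $\int_E\Lambda\le C_1\operatorname{Leb}(E)$.

For $x<x_0$ put $\mathcal G=\varnothing$. The large constant $x_0$ is fixed in Section 4.

**Lemma 3.3.** *For suitable $b$ and $C_1$, we have $\mathbb P_x(\mathcal G^c)\le Ce^{-cx}$.*

*Proof.* The first two conditions follow from Lemma 3.1 and Markov's inequality.

For the third, let $r=e^{-ax/2}$ and let $\Lambda_r(z)$ be $\Lambda(z)$ times the indicator of $\mathcal R$ for the disc $B(z,r)$. Under the first condition, $\Lambda_r=\Lambda$ on $B_{0.8}$. Lemma 3.2 bounds the first two moments of $\Lambda_r(z)$ given $x(z,r)$ by constants.

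Subtract the conditional mean, and apply (2.6) and Chebyshev's inequality. For $C_1$ large, the integral of $\Lambda_r$ over a given square $E$ exceeds $C_1\operatorname{Leb}(E)$ with probability at most $C(re^{bx})^c$. There are $O(e^{2bx})$ squares, so it suffices to take $b$ small. ∎

## 4. Convergence of local charts

On $\mathcal R$, for $s\le2/3$, let $D_s$ be the union of $M(B_s)$ with the compact components of its complement. It is a simply connected, relatively compact domain in $M$.

Suppose that the cells meeting $B_{0.9}$ have diameter at most $\varepsilon$. The cells meeting $\{|z|\ge s+2\varepsilon\}$ span an infinite connected subgraph and do not meet $B_s$. So none of their vertices lies in $D_s$. It follows that $D_s$ is determined by the environment in $\mathbb D$, and that $G(D_s)\subset B_{s+4\varepsilon}$.

The **chart** of $\mathbb D$ is the conformal bijection $u:D_{1/2}\to B_{1/2}$ with
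$$u(v(0))=0,\qquad u(v(1/4))>0,\qquad \operatorname{Im}u(v(i/4))\ge0.$$
We say that charts *converge* to a homeomorphism $F$ of $B_{1/2}$ if $u-F\circ G\to0$ uniformly on $\{|G|\le s\}$ for each $s<1/2$, and $G\circ u^{-1}\to F^{-1}$ locally uniformly.

**Lemma 4.1.** *There is $K=K(\gamma)\ge1$ with the following property. Any deterministic sequence of good configurations with $x\to\infty$ has a subsequence whose charts converge to a $K$-quasiconformal homeomorphism of $B_{1/2}$ fixing $0$, possibly reversing orientation.*

*Proof.* On each triangle, $\|\nabla G\|$ is at most $C$ times the sum of the diameters of its three cells. So the good event gives a constant $K$ such that, for compact $E\subset B_{3/4}$,
$$\limsup\int_{D_{2/3}\cap\{G\in E\}}\|\nabla G\|^2\,dA\le K\operatorname{Leb}(E). \tag{4.1}$$
Let $\tilde u:D_{2/3}\to\mathbb D$ be a conformal bijection with $\tilde u(v(0))=0$.

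*Equicontinuity.* Let $z\in B_{2/3}$. Take a logarithmic cutoff function, equal to $1$ on $B(z,2\delta)$ and compactly supported in $B_{2/3}$, and compose it with $G$. By (4.1), the connected set $\tilde u(M(B(z,\delta)))$ has capacity $O(1/\log(1/\delta))$ in $\mathbb D$ in the limit, locally uniformly in $z$. Its hyperbolic diameter is therefore small when $\delta$ is small. By the Arzelà–Ascoli argument, along a subsequence $\tilde u-\tilde F\circ G\to0$ locally uniformly, for some continuous $\tilde F:B_{2/3}\to\mathbb D$.

*Injectivity.* Suppose that points $y\in D_{2/3}$ satisfy $\tilde u(y)\to\tilde F(z)$ and $G(y)\to z'\ne z$. Choose unbounded connected neighbourhoods $E$ of $z$ and $E'$ of $z'$ at positive distance from each other.

The sets $M(E)$ and $M(E')$ are connected and leave $D_{2/3}$. So their images under $\tilde u$ meet every circle about $\tilde F(z)$ with radius between $o(1)$ and a fixed positive number. On each such circle the oscillation of $G\circ\tilde u^{-1}$ is bounded below. Its Dirichlet energy must then diverge, contrary to (4.1).

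Thus $\tilde F$ is injective, and $G\circ\tilde u^{-1}\to V:=\tilde F^{-1}$ locally uniformly on $\tilde F(B_{2/3})$.

*Quasiconformality.* By (4.1) and lower semicontinuity, $V\in W^{1,2}_{\rm loc}$ and $\int_E\|\nabla V\|^2\le K\operatorname{Leb}(V(E))$ for closed discs $E$. Differentiating gives $\|\nabla V\|^2\le K|\det\nabla V|$ almost everywhere.

Finally, $\tilde u(D_{1/2})$ converges to $\tilde F(B_{1/2})$ in the Carathéodory sense. So along a further subsequence $u\circ\tilde u^{-1}$ converges to a conformal map from this domain onto $B_{1/2}$. ∎

**Proposition 4.2.** *As $x\to\infty$, the chart of $\mathbb D$ converges to the identity in $\mathbb P_x$-probability.*

*Proof.* By Lemmas 3.3 and 4.1, any sequence has a subsequence along which the charts of $\mathbb D$ and of all rational discs $B(z,r)\subset B_{1/2}$ converge jointly in law. Call the limits $F$ and $F_{z,r}$. Transition maps between charts are conformal, so $F(z+r\,\cdot)$ is a conformal image of $F_{z,r}$.

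Let $\beta$ be the Beltrami coefficient of whichever of $F,\bar F$ preserves orientation. Its average $\beta_r(z)$ over $B(z,r/2)$ is a function of $F_{z,r}$. Rotating the environment in $B(z,r)$ by a right angle changes the sign of this function.

The rotation preserves the conditional law of that environment given its size. Apply (2.6) to the difference between a bounded function and its rotated version. It shows that the rotation changes the joint law of the environments in $B(z,r)$ and $B(z',r)$ by at most $C(r/|z-z'|)^c$ in total variation. This bound passes to the limiting charts, so
$$\big|\mathbb E\big[\beta_r(z)\overline{\beta_r(z')}\big]\big|\le C\,(r/|z-z'|)^c.$$
By continuity this also holds for irrational centres. Letting $r\to0$ gives $\mathbb E|\int f\beta|^2=0$ for every test function $f$. Hence $\beta=0$, so $F$ is an isometry, and the normalisation makes it the identity. ∎

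Let $\theta(s+it)=(1-8|s|)_+(1-8|t|)_+$. This function is supported in $B_{1/4}$ and has integral $1/64$. Its translates by $\frac18\mathbb Z^2$ sum to $1$.

The $K$-quasiconformal self-maps of a disc that fix its centre form a compact family. By Mori's theorem they are uniformly Hölder with exponent $\alpha=1/K$ [A]. Lemma 4.1 therefore allows us to fix $x_0$ and $b_0\in(1/4,1/2)$ such that, on $\mathcal G$,
$$|u|\le b_0\ \text{ on }\{|G|\le1/4\},\qquad\int\theta(G)\,d\nu_u\ge c. \tag{4.2}$$

## 5. Convergence of the conformal factor to the GFF

### 5.1 Definitions and statement

Write $\sigma=\sigma_u$ and $\nu=\nu_u$ for the chart of $\mathbb D$. Define
$$m(x)=\frac{\mathbb E_x\big[\mathbf 1_{\mathcal G}\int\theta(G)\,\sigma\,d\nu\big]}{\mathbb E_x\big[\mathbf 1_{\mathcal G}\int\theta(G)\,d\nu\big]}\quad(x\ge x_0),\qquad m(x)=0\quad(x<x_0).$$

Our test functions depend on both coordinates $G$ and $u$. Let $\mathcal L$ be the space of bounded Lipschitz functions $\varphi(a,b)$ on $\mathbb C^2$ that vanish for $|a|\ge1/4$. Its norm $\|\varphi\|$ is the supremum norm plus the Lipschitz constant. Put
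$$I(\varphi)=\mathbf 1_{\mathcal G}\int\varphi(G,u)\,(\sigma-m(x))\,d\nu,\qquad X=I(\theta),\qquad Y=\sup_{\|\varphi\|\le1}|I(\varphi)|,$$
where $\theta$ is viewed as a function of $a$. Then $\mathbb E_xX=0$ and $|X|\le CY$. Lemma 2.1 and (4.2) give the deterministic bound
$$|m(x)|+Y\le C(1+x_+). \tag{5.1}$$

By (4.2), a test function need only be specified for $|b|\le b_0$. We extend it by composing with the nearest-point projection onto that disc.

**Theorem 5.1.** *We have $\sup_x\mathbb E_xY^2<\infty$ and $|m(x)-m(x')|\le C(1+|x-x'|)$. As $x\to\infty$,*
$$m(x+a)-m(x)\to\frac a{\gamma Q}$$
*locally uniformly in $a$. Moreover, for each $\varphi\in\mathcal L$,*
$$I(\varphi)-\frac1Q\int\Phi(z)\,\varphi(z,z)\,dz\to0\quad\text{in probability.}$$

Set $p=4/\alpha\ge4$, and let $[Y]_x=\sup_{y>0}y\,\mathbb P_x(Y>y)^{1/p}$ be the weak $L^p$ norm of $Y$. The main task is to bound the nondecreasing function
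$$S(x)=1+\sup_{x'\le x}\Big([Y]_{x'}+\sup_{|a|\le1}|m(x'+a)-m(x')|\Big).$$
For now, (5.1) only gives $S(x)\le C(1+x_+)$.

### 5.2 Splitting into local contributions

Fix $r=e^{-t}\le1/100$, and let $z_i$ range over $\frac r8\mathbb Z^2\cap B_{1/3}$. A subscript $i$ denotes the counterpart of an object for the disc $B(z_i,r)$. In particular $x_i=x(z_i,r)$ and $G_i=(G-z_i)/r$.

Let $\mathcal E$ be the event that $\mathcal G$ and all the $\mathcal G_i$ hold, and that $x_i\le3x/2$ for all $i$. Then $\mathbb P_x(\mathcal E^c)\le C_re^{-cx}$.

On $\mathcal E$ we have $u=g_i\circ u_i$ for conformal maps $g_i:B_{1/2}\to B_{1/2}$. Insert the partition of unity $\sum_i\theta(G_i)$ and use (2.1). This gives the exact identity
$$I(\varphi)=\sum_iI_i(\varphi_i)+\sum_i\int\theta(G_i)\,\varphi(G,u)\,\big(m(x_i)-m(x)-\log|g_i'(u_i)|\big)\,d\nu, \tag{5.2}$$
where
$$\varphi_i(a,b)=\theta(a)\,\varphi(z_i+ra,\,g_i(b))\,|g_i'(b)|^2.$$
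We use it twice: once for typical behaviour and once for tails.

**Lemma 5.2.** *Let*
$$J_r(\varphi)=\sum_ir^2\varphi(z_i,z_i)\Big(X_i+\frac{m(x_i)-m(x)+t}{64}\Big).$$
*Then*
$$\limsup_{x\to\infty}\ \frac{\mathbb E_x\sup_{\|\varphi\|\le1}|I(\varphi)-J_r(\varphi)|}{S(3x/2)}\le Crt, \tag{5.3}$$
*and*
$$\lim_{r\to0}\ \limsup_{x\to\infty}\ \frac{\mathbb E_x\sup_{\|\varphi\|\le1}\big|\sum_ir^2\varphi(z_i,z_i)X_i\big|}{S(3x/2)}=0. \tag{5.4}$$

*Proof.* Write $s=S(3x/2)$. By (5.1) and Gaussian tails, the event $\{x_i>3x/2\}$ contributes negligibly to all the moments below. So for large $x$,
$$\|Y\|_2+\|Y_i\|_2\le Cs,\qquad\|m(x_i)-m(x)\|_2\le Cts. \tag{5.5}$$

By Proposition 4.2, $g_i(b)\to z_i+rb$ in probability, locally uniformly and with all derivatives. Hence, uniformly over $\|\varphi\|\le1$,
$$\|\varphi_i-r^2\varphi(z_i,z_i)\theta\|\le Cr^3+o(1),$$
$$\int\theta(G_i)\,\varphi(G,u)\,d\nu=\frac{r^2}{64}\varphi(z_i,z_i)+O(r^3)+o(1).$$
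Also $-\log|g_i'(u_i)|=t+o(1)$ on the support of $\theta(G_i)$. It follows from (5.2) that, with probability tending to one,
$$\sup_{\|\varphi\|\le1}|I(\varphi)-J_r(\varphi)|\le Cr^3\sum_i\big(Y_i+|m(x_i)-m(x)|+t\big).$$
There are $O(r^{-2})$ indices. By (5.5) and Cauchy–Schwarz, the exceptional event contributes $o(s)$ to the expectation. This proves (5.3).

The definition of $m$ gives $\mathbb E[X_i\mid x_i]=0$. By (2.6) and (5.5), for each fixed $\varphi$ the sum in (5.4) has $L^2$ norm at most $Cr^{c}s$. The functions $z\mapsto\varphi(z,z)$ with $\|\varphi\|\le1$ have a finite $\varepsilon$-net in the supremum norm. Replacing a function by a member of the net costs at most $\varepsilon r^2\sum_i|X_i|$, whose mean is at most $C\varepsilon s$. This proves (5.4). ∎

**Lemma 5.3.** *We have*
$$\lim_{A\to\infty}\ \limsup_{x\to\infty}\ \sup_{y\ge A}\ y^p\,\mathbb P_x\big(Y>yS(2x)\big)=0.$$

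*Proof.* Write $s=S(2x)$, and on $\mathcal E$ put $w_i=|g_i'(0)|^2$. By Koebe's distortion theorem and (4.2), $w_i$ is comparable to $\int\theta(G_i)\,d\nu$, and $\|\varphi_i\|\le Cw_i\|\varphi\|$. For $x$ large in terms of $r$, Lemma 4.1 and Mori's theorem show that the image of $g_i$ has diameter at most $Cr^\alpha$. So, deterministically on $\mathcal E$,
$$\sum_iw_i\le C,\qquad\max_iw_i\le Cr^\alpha.$$
Since $w_i|\log w_i|$ is bounded, (5.2) gives
$$Y\le C\sum_iw_iY_i+C_rs\big(1+\max_i|x_i-x|\big).$$

Take an index at which $Y_i$ is largest. Only boundedly many of the $z_j$ lie within $3r$ of the corresponding point. Separating these indices from the rest yields
$$\sum_iw_iY_i\le Cr^\alpha\max_iY_i+C\max_{|z_i-z_j|\ge3r}\min(Y_i,Y_j).$$

Let $E_i(y)=\{Y_i>ys,\ x_i\le3x/2\}$. Its probability given $x_i$ is at most $y^{-p}$. If $|z_i-z_j|\ge3r$, use Hölder's inequality and (2.4) at $z_i$, with $\rho=2r$, to get
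$$\mathbb P(E_i(y)\cap E_j(y))\le\mathbb P(E_j(y))^{3/4}\,\big\|\mathbb P(E_i(y)\mid\mathcal F)\big\|_4\le Cy^{-5p/4}.$$

Now take union bounds, and use (5.1) on $\mathcal E^c$ and Gaussian tails for $x_i-x$. For $y\ge1$ this gives
$$\mathbb P_x(Y>ys)\le C_re^{-cx}\mathbf 1_{\{y\le Cx\}}+Cr^{\alpha p-2}y^{-p}+C_ry^{-5p/4}.$$
Since $\alpha p=4$, the limit in the statement is at most $Cr^2$. Let $r\to0$. ∎

### 5.3 The slope of the mean

**Lemma 5.4.** *As $x\to\infty$, locally uniformly in $a$,*
$$m(x+a)-m(x)-\frac a{\gamma Q}=o(S(2x)).$$

*Proof.* Put
$$d(a)=\frac{m(\min\{x+a,2x\})-m(x)-a/(\gamma Q)}{S(2x)}.$$
Then $d(0)=0$ and $|d(a)-d(a')|\le C(1+|a-a'|)$. Let $\xi_t$ be Gaussian with mean $-\gamma Qt$ and variance $\gamma^2t$, and set $P_td(a)=\mathbb E\,d(a+\xi_t)$.

Apply (5.3) at size $x+a$ with $\varphi=\theta$, and take expectations. The variables $X$ and $X_i$ have mean zero. Each $x_i$ has the law of $x+a+\xi_t$, and $\sum_ir^2\theta(z_i)$ is bounded below. The truncation in the definition of $d$ is negligible by (5.1). Hence, for fixed large $t$ and locally uniformly in $a$,
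$$|P_td(a)-d(a)|\le Cte^{-t}+o(1). \tag{5.6}$$

Differentiate the Gaussian kernel twice and use the bound on the increments of $d$. This gives $|(P_td)''|\le Ct^{-1/2}$ everywhere. Taylor's formula then gives
$$P_{t+1}d=P_1P_td=P_td-\gamma Q\,(P_td)'+O(t^{-1/2}).$$
By (5.6) at times $t$ and $t+1$, we get $|(P_td)'|\le Ct^{-1/2}+o(1)$ locally uniformly. Using (5.6) once more,
$$|d(a)|\le C(1+|a|)\,t^{-1/2}+o(1).$$
Let $x\to\infty$ and then $t\to\infty$. ∎

### 5.4 Proof of Theorem 5.1

Suppose that $S(x)\to\infty$. For fixed $r$, Lemma 5.4 shows that $m(x_i)-m(x)+t=o(S(2x))$ in probability. Letting $r\to0$ in Lemma 5.2, we find that $Y/S(2x)\to0$ in probability. Together with Lemma 5.3, this gives $[Y]_x=o(S(2x))$.

The increments of $m$ are also $o(S(2x))$, by Lemma 5.4. Since $S$ increases to infinity, it follows that $S(x)=o(S(2x))$. In particular $S(2x)\ge4S(x)$ for all large $x$, which contradicts the linear bound on $S$.

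So $S$ is bounded. This proves the two uniform bounds in the theorem, and Lemma 5.4 gives the limit of the increments of $m$. By (2.3), for fixed $r$,
$$m(x_i)-m(x)+t\longrightarrow\frac{\gamma\Phi_r(z_i)-\gamma Qt}{\gamma Q}+t=\frac{\Phi_r(z_i)}Q .$$
By Lemma 5.2, $I(\varphi)$ therefore differs from
$$\frac1Q\sum_i\Big(\frac r8\Big)^2\varphi(z_i,z_i)\,\Phi_r(z_i)$$
by an error that tends to zero in probability as $x\to\infty$ and then $r\to0$. This Riemann sum converges in $L^2$ to $Q^{-1}\int\Phi(z)\varphi(z,z)\,dz$, because the logarithmic covariance is integrable. ∎

## 6. Joint convergence on the quantum cone

We now prove Theorems 1.1 and 1.2. Work with the cone $\Phi^{\rm c}$ and Poisson rate $n=e^x$. Define sizes by (2.3) with $\Phi^{\rm c}$ in place of $\Phi$. Let $U$ be a uniformising map of $M$, onto the plane or a disc, normalised so that the vertices $0$ and $n$ go to $0$ and $\eta(1)$.

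**Step 1: transfer of the local results.** Let $B(z,r)$ have closure in $\mathbb D\setminus\{0\}$. By (F3), given its size, its rescaled environment differs from $\mathbb P_{x(z,r)}$ by a smooth shift of the field. By the Cameron–Martin theorem, its law has a density in $L^2$. The norm of this density is uniformly bounded when $r\le|z|/2$. So Lemma 3.3, Proposition 4.2 and the limits in Theorem 5.1 hold for this disc, and its variable $Y$ has bounded mean.

By the scaling in (F3), the same is true for the dilations by $R_k$ of all rational such discs. Call this countable family of discs *admissible*. The concentric discs of one quarter the radius cover $\mathbb C\setminus\{0\}$.

**Step 2: the embedding.** From any sequence of values of $n$, extract a subsequence along which the charts of all admissible discs converge almost surely. In each chart, $U$ is an injective conformal map omitting $0$, and such maps form a normal family. Their subsequential limits agree on overlaps. They define a map $g$ on $\mathbb C\setminus\{0\}$, which fixes $\eta(1)$ by the law of large numbers for the Poisson process.

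For each $s>0$ and large $n$, the set $M(\partial B_s)$ separates the vertex $0$ from infinity. Its image under $U$ therefore surrounds $0$, so $g$ is not constant. By Hurwitz's theorem, $g$ is an injective conformal map of $\mathbb C\setminus\{0\}$ into itself. It also preserves the nesting of circles. Hence $g$ is the identity or the reflection in the line through $0$ and $\eta(1)$.

After reflecting $U$ when necessary, we conclude that $U-G\to0$ in probability, uniformly on $M(E)$ for every bounded $E$. Near the origin this follows from the separation property. That property also shows that the preimage under $U$ of a bounded set lies, with high probability, in $M(E)$ for some bounded $E$. Thus $\frac1n\sum_v\delta_{U(v)}\to\mu_{\Phi^{\rm c}}$.

Suppose the surface of Section 1.1 were conformally a disc with positive probability. On that event, take a uniformising map onto $\mathbb D$ sending the vertex $0$ to the centre. The vertex $n$ tends to the boundary, so the normalised maps stay bounded as $n\to\infty$. This contradicts the convergence just proved. Hence $M$ is almost surely conformally the plane.

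**Step 3: away from the origin.** Let $f\in C_c^\infty(\mathbb C)$. Let $B(z,r)$ be admissible, with chart $u$, and let $\psi$ be smooth and supported in $B(z,r/4)$. Write $U=g_n\circ u$, so that $g_n(b)\to z+rb$.

The test functions $\psi(z+ra)f(g_n(b))|g_n'(b)|^2$ converge in $C^1$ on $\{|b|\le b_0\}$. They may be random. However, $Y$ is tight and $C^1$ is separable, so the limit in Theorem 5.1 applies to them. We also have
$$m(x(z,r))-m(x)-\log|g_n'|\longrightarrow\Phi^{\rm c}_r(z)/Q,$$
which restores the circle average subtracted in the rescaling. So (2.1) gives
$$\int\psi(G)f(U)\,(\sigma_U-m(x))\,d\nu_U\longrightarrow\frac1Q\int\Phi^{\rm c}\,\psi f\quad\text{in probability.} \tag{6.1}$$
By a partition of unity, (6.1) holds for every $\psi\in C_c^\infty(\mathbb C\setminus\{0\})$.

**Step 4: near the origin.** Cover each annulus $\{2^{-j-1}\le|z|\le2^{-j}\}$, $j\ge1$, by a bounded number of discs $B(z,r/4)$ with $r=|z|/2$. Choose these covers, and a subordinate partition of unity, invariantly under dyadic scaling.

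At level $j$ the variable $x(z,r)-x$ is Gaussian, with mean and variance $O(j)$. Fix a small $\varepsilon>0$. With probability tending to one, all the discs at levels $j\le\varepsilon x$ have size at least $x/2$ and are good.

On this event, $G$ has energy $O(4^{-j})$ over the $j$th annulus. A logarithmic cutoff then shows that $M(B_{2^{-j}})$ has capacity at most $C/j$ in $M(B_{1/4})$, for $4\le j\le\varepsilon x-1$. Its image under $U$ is connected, and $U(M(B_{1/4}))\subset\mathbb D$ with high probability. Hence
$$\operatorname{diam}U\big(M(B_{2^{-j}})\big)\le Ce^{-cj}.$$

As in the proof of Lemma 5.3, a disc at level $j$ therefore contributes at most
$$C_f\,e^{-cj}\big(1+Y_{z,r}+|m(x(z,r))-m(x)|\big)$$
to $\int f(U)(\sigma_U-m(x))\,d\nu_U$. This bound has mean at most $C_f\,je^{-cj}$. So the levels between $j_0$ and $\varepsilon x-1$ contribute an amount that is small in probability when $j_0$ is large.

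The remaining central region has $\nu_U$-measure at most $Ce^{-c\varepsilon x}$, and so does its neighbourhood of radius $2$ in $M$. With high probability all the vertices there have labels in $[-n^2,n^2]$. By the degree estimate in the proof of Lemma 3.1 and a union bound, their degrees are at most $Cx$. Lemma 2.1 and (5.1) bound the contribution of this region by $C_f(xe^{-c\varepsilon x}+e^{-x})$, which tends to zero.

On the limiting side, the pairing of $\Phi^{\rm c}f$ with a smooth cutoff at scale $2^{-j_0}$ tends to zero as $j_0\to\infty$. Combining these bounds with (6.1) gives
$$\int f\,(\sigma_U\circ U^{-1}-m(\log n))\,dz\longrightarrow\frac1Q\int\Phi^{\rm c}f\quad\text{in probability.}$$

**Step 5: conclusion.** Divide $U$ by $\eta(1)$. By (2.1), the limit becomes
$$\frac1Q\Phi^{\rm c}(\eta(1)\,\cdot)+\log|\eta(1)|=\frac1Q\Phi^*.$$
Exchanging $L$ and $R$ shows that the laws of the discrete objects are invariant under complex conjugation, as is the law of $\Phi^*$. So the reflection made in Step 2 does not affect convergence in law. This proves Theorem 1.2, jointly with the convergence of the counting measure. Replacing $f$ by $-\Delta f$ and using (2.2) completes the proof of Theorem 1.1. ∎
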